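\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\Ran}{\operatorname{Range}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Boundary distance functions of simple surfaces]{Range characterization and inversion for the boundary distance function of simple surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

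\begin{abstract}
We determine which functions of two points on a circle are boundary distance functions of simple Riemannian surfaces. Apart from the evident open conditions, the only constraint is one explicit quadratic inequality: Mukhometov's form must be nonpositive on the range of the Pestov--Uhlmann boundary operator, which can be written down from the candidate function alone. We also reconstruct the surface. Its interior points are the fixed-point-free involutions of the circle which satisfy a family of moment conditions, and its distance is given by Crofton's formula.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian surface which is {\em simple}: its boundary is strictly convex, every geodesic reaches the boundary, and there are no conjugate points. Then $M$ is a disc. The {\em boundary distance function} $d_g$ is the restriction of the Riemannian distance to $\p M\times\p M$. It records the travel times through a medium, and its linearization with respect to $g$ is a geodesic ray transform.

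Michel \cite{Mi} conjectured that $d_g$ determines a simple metric up to an isometry fixing the boundary. After the work of Mukhometov \cite{Mu}, Croke \cite{Cr} and Otal \cite{Ot}, this was proved for surfaces by Pestov and Uhlmann \cite{PU1}. This article is about the corresponding existence problem: {\em which functions are of the form $d_g$, and how does one build $g$ from such a function?}

For ray transforms on a {\em given} simple surface, range questions are well understood. Pestov and Uhlmann \cite{PU2} described the range over functions and one-forms by a boundary operator $P$, made of the scattering relation and the fiberwise Hilbert transform. Their result was extended to unitary connections and tensors in \cite{PSU1}, and to attenuated transforms, with inversion formulas, by Assylbekov, Monard and Uhlmann \cite{AMU}. Bohr and Paternain \cite{BP} obtained a nonlinear version for the scattering data of connections and Higgs fields. Each of these theorems presupposes that the scattering relation comes from a simple metric.

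Much less is known about the metric itself. The rotationally symmetric case reduces to Abel inversion, as found by Herglotz \cite{He}. For Finsler metrics the problem is flexible \cite{Ar}: by a theorem of Burago and Ivanov \cite{BI}, small perturbations of the boundary distance function of a simple Finsler metric are again of this kind. The Riemannian problem is different, because its linearization has an infinite-dimensional cokernel. One therefore expects infinitely many nonlinear constraints on $d_g$. To our knowledge they have not been identified before, even near the Euclidean disc.

We show that all these constraints are contained in one inequality. The operator $P$ makes sense for any candidate function $d$, whether or not it comes from a metric. If it does, the range of $P$ consists of ray transforms, so it obeys Mukhometov's energy inequality. Our main theorem is the converse: if the range of $P$ obeys this inequality, then $d=d_g$ for a smooth simple metric. No smallness, symmetry or analyticity is assumed. The proof constructs the surface directly from $d$, without solving a Calder\'on problem or a conformal boundary rigidity problem.

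Several of the ideas have a history elsewhere. LeBrun and Mason \cite{LM} recovered the points of a Zoll surface as holomorphic discs with boundary on its space of geodesics. The related transport twistor space of a simple surface is studied in \cite{BP,BMP}. Here no complex surface is available beforehand, and we work instead with an algebra of functions on the boundary. The passage from a closed range condition to a large supply of such functions is modelled on the embedding theory of CR manifolds \cite{BdM,Ko}. The role of the inequality resembles that of the CR Paneitz operator in \cite{CCY,Ta}. Our moment conditions are of the type considered in \cite{HL}, and the counting argument in Lemma \ref{lem:disc} is familiar from \cite{SW}. For an existence theorem of a similar spirit for the Dirichlet-to-Neumann map of a surface, see \cite{HM}.

\section{Statements of main results}\label{sec:main}

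Let $\T=\R/2\pi\Z$. We call a function $d$ on $\T\times\T$ {\em admissible} if
\begin{equation}\label{eq:adm}
d(s,t)=\Big|\sin\frac{t-s}2\Big|\,d_0(s,t),\qquad
\p_s\p_t d(s,t)=\frac12\Big|\sin\frac{t-s}2\Big|\,\varrho(s,t)\quad(s\ne t),
\end{equation}
where $d_0$ and $\varrho$ are smooth, symmetric and positive on all of $\T\times\T$. This is an open condition on the symmetric function $d_0$. Every $d_g$ is admissible, see Section \ref{sec:torus}. After reparametrizing the circle and multiplying $d$ by a constant, we may and do assume that $d_0(s,s)=2$, so that $s$ is arclength.

The unit circle bundle over the boundary can be built from $d$. Put
\[
\varphi=\frac{s+t}2,\qquad \psi=\frac{t-s}2,\qquad Y=\{(\varphi,\psi)\in\T\times\T\}.
\]
We use $(s,t)$ as local coordinates on the torus $Y$. Its {\em fibers} are the circles $s=\mathrm{const}$, on which $t$ is defined modulo $4\pi$. The signed distance $\tilde d=d_0\sin\psi$ is smooth on $Y$. The equation
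\begin{equation}\label{eq:theta}
\cos\theta=-\p_s\tilde d,\qquad \theta(s,s)=0,\qquad \p_t\theta>0,
\end{equation}
defines a smooth angle $\theta$ on each fiber. A function on $Y$ is {\em holomorphic} if its Fourier series in $\theta$ has no negative modes. It is {\em invariant} if it is unchanged by the involution $\alpha(s,t)=(t,s)$. Define the Hilbert transform on each fiber by $He^{ik\theta}=-i\sgn(k)e^{ik\theta}$, with $\sgn0=0$. For invariant $w\in C^\infty(Y)$ set
\[
Pw=(Hw)\circ\alpha-Hw .
\]
If $d=d_g$, then $Y=\p SM$, $\alpha$ is the scattering relation, and $P$ is the operator of \cite{PU2}.

\begin{Theorem}\label{thm:range}
For an admissible function $d$ the following are equivalent.
\begin{enumerate}
\item[$(i)$] $d$ is the boundary distance function of a smooth simple Riemannian surface.
\item[$(ii)$] For every real invariant $w\in C^\infty(Y)$,
\begin{equation}\label{eq:main}
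\int_Y\p_s(Pw)\,\p_t(Pw)\,ds\,dt\le0 .
\end{equation}
\item[$(iii)$] In $L^2(Y)$, the sum of the subspace of invariant functions and the subspace of holomorphic functions is closed.
\end{enumerate}
\end{Theorem}

We now describe the surface. The space of oriented chords is the annulus
\[
\cG=Y/\alpha=\{(\varphi,p)\in\T\times[-1,1]\},\qquad p=\cos\psi .
\]
The chord $(\varphi,p)$ has endpoints $\varphi\mp\arccos p$. Smooth invariant functions, such as $\varrho$, are the same as smooth functions on $\cG$. Let $\cA$ be the algebra of smooth functions on $Y$ which are both invariant and holomorphic. Let $\cA_2\subset\cA$ be the ideal of those having only modes $\ge2$ in $\theta$. Both are defined by linear equations involving $d$ alone.

A {\em loop} is a smooth function $q:\T\to[-1,1]$ with $q(\varphi+\pi)=-q(\varphi)$. We identify it with its graph in $\cG$. The chords with an endpoint at $s$ form the {\em boundary loop}
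\[
q_s(\varphi)=\cos(\varphi-s).
\]
A loop is {\em transversal} if $|q|<1$ and $s_q(\varphi):=\varphi-\arccos q(\varphi)$ has positive derivative. Its chords then join $s_q(\varphi)$ to $s_q(\varphi+\pi)$. Thus transversal loops correspond to smooth fixed-point-free involutions of the circle.

\begin{Theorem}\label{thm:inversion}
Let $(M,g)$ be a simple surface and $d=d_g$. For $x\in M$, the geodesics through $x$ form a loop $q_x$. The map $x\mapsto q_x$ is a bijection from the interior of $M$ onto the set of transversal loops $q$ such that
\begin{equation}\label{eq:moment}
\int_\T\int_{\cos\varphi}^{q(\varphi)}k\,\varrho\,dp\,d\varphi=0\qquad\text{for all }k\in\cA_2 .
\end{equation}
The distance between any two points of $M$ is
\begin{equation}\label{eq:crofton}
\operatorname{dist}_g(x,y)=\frac14\int_\T\Big|\int_{q_x(\varphi)}^{q_y(\varphi)}\varrho\,dp\Big|\,d\varphi .
\end{equation}
\end{Theorem}

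The first assertion below requires no bounds on the metrics involved.

\begin{Corollary}\label{cor}
\begin{enumerate}
\item If boundary distance functions of simple surfaces converge to an admissible $d$, in the sense that the factors $d_0$ converge in $C^\infty$, then $d$ is the boundary distance function of a simple surface.
\item If an admissible $d$ does not come from a simple surface, then the left side of \eqref{eq:main} is positive definite on subspaces of arbitrarily large dimension.
\item For small $\epsilon\ne0$, the function $2|\sin\frac{t-s}2|+\epsilon|\sin\frac{t-s}2|^3\cos2(s+t)$ is admissible and does not come from a simple surface.
\end{enumerate}
\end{Corollary}

\noindent{\bf Outline and roadmap of proofs.} Section \ref{sec:prelim} collects facts about the torus $Y$. In Section \ref{sec:closed} we prove $(i)\Rightarrow(ii)\Rightarrow(iii)$. We then deduce from $(iii)$ that $\cA$ is large and that an additive splitting problem on $Y$ can be solved. Section \ref{sec:loops} shows that a transversal loop satisfies \eqref{eq:moment} exactly when it is the zero set of a suitable element of $\cA$. It also singles out the set $\cM$ of such loops, together with the boundary loops, on which $\cA$ restricts to a disc algebra. In Section \ref{sec:surface} we prove that $\cM$ is a compact surface with boundary $\T$. In Section \ref{sec:proofs} we find the metric by differentiating \eqref{eq:moment}, and complete the proofs.

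\section{Preliminaries}\label{sec:prelim}

\subsection{The boundary torus and the space of chords}\label{sec:torus}

Let $d$ be admissible. The function $-\p_s\tilde d$ equals $1$ at $t=s$ and changes sign under $t\mapsto t+2\pi$. Its $t$-derivative is $-\frac12\varrho\sin\psi$. So its only critical points on a fiber are a nondegenerate maximum $1$ and a nondegenerate minimum $-1$. Hence \eqref{eq:theta} has a unique smooth solution, and $\theta(s,t+2\pi)=\theta(s,t)+\pi$. We write $\mu=e^{i\theta}$.

If $(M,g)$ is simple, its squared distance is smooth, which gives the first identity in \eqref{eq:adm}. By the first variation formula, $-\p_sd_g=\cos\theta$ for $0<t-s<2\pi$, where $\theta$ is the angle between the boundary and the geodesic from $s$ to $t$. The absence of conjugate points gives $\p_t\theta>0$, and on the diagonal $\p_t\theta$ is half the geodesic curvature. So $d_g$ is admissible. We refer to \cite{PSU2} for these standard facts about simple surfaces.

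The antipodal map $\theta\mapsto\theta+\pi$ commutes with $\alpha$ and acts on $\cG$ by $(\varphi,p)\mapsto(\varphi+\pi,-p)$. The words {\em even} and {\em odd} always refer to this map, or to $\varphi\mapsto\varphi+\pi$ for functions on $\T$. The functions $\varrho$ and $\psi-\theta$ are even. An odd element of $\cA$ has only modes $\ge1$, so its square lies in $\cA_2$.

The signed measure
\[
\omega=\sin\theta\,d\theta\,ds=\tfrac12\varrho\sin\psi\,ds\,dt
\]
changes sign under $\alpha$. On $Y_+=\{0<\psi<\pi\}$, identified with the interior of $\cG$, it equals $\varrho\,d\varphi\,dp$. The fiber over $s$ is parametrized by $\varphi$ and projects to the graph of $q_s$. Along it,
\begin{equation}\label{eq:fiber}
\sin\theta\,d\theta=\varrho\sin\psi\,d\varphi,\qquad \p_sq_s=\sin\psi .
\end{equation}

For a function $w$ on $\cG$ and a loop $q$, put $w|_q(\varphi)=w(\varphi,q(\varphi))$. If $|q|<1$, the zeros of $q_s-q$ lie on the two curves $s=s_q(\varphi)$ and $s=s_q(\varphi+\pi)$. Along each of them,
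\begin{equation}\label{eq:zeros}
(q_s-q)'(\varphi)=-\sin\psi\,\frac{ds}{d\varphi}.
\end{equation}
If instead $q(\varphi_0)=1$, then $q_{\varphi_0}-q$ has a multiple zero. Therefore a loop is transversal if and only if all zeros of all the functions $q_s-q$ are simple. In that case each of them has exactly two zeros.

\subsection{Fourier analysis on \texorpdfstring{$Y$}{Y}}

Let $\Pi_-$ and $\Pi_0$ be the projections onto the negative modes and the zero mode in $\theta$, and let $\Pi=1-\Pi_-$. A prime on an operator or on a function on $Y$ denotes conjugation or pullback by $\alpha$.

Functions on $Y$ also have Fourier series in $e^{i(\sigma s+\tau t)}$, where $\sigma,\tau\in\frac12\Z$ and $\sigma+\tau\in\Z$. An increasing diffeomorphism of the circle changes the Cauchy kernel by a smooth kernel. Hence $\Pi_-=1_{\tau<0}+K$, where $K$ acts on each fiber by a smooth kernel depending smoothly on $s$. The Fourier matrix of such an operator satisfies
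\begin{equation}\label{eq:K}
|K(\sigma_1,\tau_1;\sigma_2,\tau_2)|\le C_N\big(\langle\tau_1\rangle\langle\tau_2\rangle\langle\sigma_1-\sigma_2\rangle\big)^{-N}\qquad\text{for all }N.
\end{equation}
It follows that $\Pi$ is bounded on every Sobolev space $H^r(Y)$, $r\in\R$. It also follows that $KK'$, $K'K$ and $[K,1_{\sigma<0}]$ are smoothing. Thus
\begin{equation}\label{eq:commute}
[\Pi,\Pi']\ \text{ is smoothing on }Y.
\end{equation}
Finally, for $a\in C^\infty(Y)$ and integers $l\to+\infty$,
\begin{equation}\label{eq:osc}
\Pi_-(ae^{il\varphi})=O(l^{-\infty}),\qquad \Pi_-(ae^{ilt})=O(l^{-\infty})\qquad\text{in }C^\infty(Y).
\end{equation}

\subsection{A Riemann--Hilbert problem}

An {\em angle} is an increasing diffeomorphism $\vartheta$ of $\T$ with $\vartheta(\varphi+\pi)=\vartheta(\varphi)+\pi$. The restriction of $\theta$ to a fiber is an example. Let $\cH_\vartheta$ be the algebra of smooth functions on $\T$ with no negative modes in $\vartheta$.

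\begin{Lemma}\label{lem:RH}
Let $n=e^{i\varphi+a}$, with $a\in C^\infty(\T)$ even. Then $n=\rho\,e^{i\vartheta}e^h$ with $\rho>0$ and $h\in\cH_\vartheta$, both even. Consider the map $(v,f)\mapsto nv+f$, where $v$ is real and odd and $f\in\cH_\vartheta$ is even. It is onto the even functions, in $C^\infty$ and after completion in $H^m$. Its kernel is two-dimensional and is given by
\[
\rho v\in\operatorname{span}_\R(\cos\vartheta,\sin\vartheta).
\]
\end{Lemma}

\begin{proof}
Choose an even $h\in\cH_\vartheta$ with the same imaginary part as $a+i(\varphi-\vartheta)$. This gives the factorization. The equation $nv+f=f_1$ says that $e^{i\vartheta}\rho v$ and $e^{-h}f_1$ have the same negative modes. This prescribes the modes $\le-3$ of the real odd function $\rho v$, and leaves its first harmonic free.
\end{proof}

We also use the following division property. If $f$ is smooth, $|z|=1$ and $(e^{i\vartheta}-z)f\in\cH_\vartheta$, then $f\in\cH_\vartheta$. Indeed the negative Fourier coefficients of $f$ all have the same modulus.

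\section{The inequality and the closed range property}\label{sec:closed}

Write $\cQ(v)=\int_Y\p_sv\,\overline{\p_tv}\,ds\,dt$. This Hermitian form is the Fourier multiplier $\sigma\tau$. It is unchanged when a function of $s\in\T$ or of $t\in\T$ alone is added to $v$. Since $P$ is real, $(ii)$ says that $\cQ(Pw)\le0$ for all complex invariant $w$.

\subsection{Necessity of the inequality}

\begin{proof}[Proof of $(i)\Rightarrow(ii)$]
A smooth invariant $w$ on $\p SM$ extends to a smooth function $w^\sharp$ on $SM$ which is constant along the geodesic flow. If $X$ is the generator of the flow, the commutator formula shows that $f=XHw^\sharp$ is the sum of a function and a one-form on $M$. Both facts are from \cite{PU1}. For real $w$, the function $f$ is real, and on $Y_+$ the value $Pw(s,t)$ is the integral of $f$ along the geodesic from $s$ to $t$.

The rest is Mukhometov's computation \cite{Mu}. Let $U(x,s)$ be the integral of $f$ along the geodesic from $s$ to $x$. Let $e^1,e^2$ be the positive orthonormal coframe at $x$ with $e^1$ dual to the direction of arrival. For interior $x$, the angle $\vartheta$ of this direction increases with $s$ and makes one turn. Write $d_xU=fe^1+he^2$. Since $\p_se^1=\vartheta_se^2$ and $\p_se^2=-\vartheta_se^1$,
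\[
d_xU\wedge d_xU_s=\Big(\vartheta_s\big(f^2-f_\vartheta^2+(h-f_\vartheta)^2\big)+\p_s(fh)\Big)\,e^1\wedge e^2 .
\]
As $f$ has only the modes $0,\pm1$, we have $\int(f^2-f_\vartheta^2)\,d\vartheta\ge0$. So the integral of the right side over $M\times\T$ is nonnegative.

At distance $r$ from the point $s$ we have $U_s=O(1)$, $d_xU=O(1)$ and $d_xU_s=O(r^{-1})$. Stokes' theorem therefore applies to the left side, and gives $-\int_{Y_+}\p_s(Pw)\,\p_t(Pw)\,ds\,dt$. This equals $-\frac12\cQ(Pw)$.
\end{proof}

\subsection{The obstruction to closed range}

Let $d$ be any admissible function, and let $T$ be the restriction of $\Pi_-$ to invariant functions. Its smooth kernel is $\cA$. Condition $(iii)$ says that $T$ has closed range in $L^2$. Define
\[
S_1=\tfrac12(\Pi\Pi'+\Pi'\Pi),\qquad B=(1+\alpha^*)\big(1-\tfrac12\Pi_-'\big)\Pi_-,
\]
where $S_1$ acts on invariant functions. Direct expansion gives $BT=1-S_1$. By \eqref{eq:commute}, the operators $S_1^2-S_1$, $TS_1$ and $S_1B$ are smoothing.

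In particular the $L^2$ spectrum of $S_1$ accumulates only at $0$ and $1$. If $\chi$ is holomorphic near the spectrum and vanishes at $0$ and $1$, then $\chi(S_1)$ is smoothing: it is the product, in either order, of $S_1^2-S_1$ and a bounded operator. Let $S_0$ be the Riesz projection of $S_1$ for a small circle about $1$ which avoids the spectrum. Let
\[
B_0=(1-S_1)^{-1}(1-S_0)B,
\]
with the inverse taken on $\ker S_0$. Then $S_0-S_1$, $B_0-B$ and $TS_0$ are smoothing. Moreover $B_0T=1-S_0$ and $B_0TB_0=B_0$. Hence $TB_0$ is a bounded projection, and
\begin{equation}\label{eq:split}
\Ran T=\Ran TB_0\oplus\Ran TS_0,\qquad \Ran TS_0=\Ran T\cap\ker B_0 .
\end{equation}

\begin{Proposition}\label{prop:rank}
Condition $(iii)$ holds if and only if $TS_0$ has finite rank. If the rank is infinite, then $w\mapsto\cQ(Pw)$ is positive definite on an infinite-dimensional space of smooth invariant functions. In particular $(ii)\Rightarrow(iii)$.
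\end{Proposition}

\begin{proof}
A compact operator has closed range exactly when it has finite rank. So the first assertion follows from \eqref{eq:split}.

Let $u=Tw$ with $w\in\Ran S_0$ smooth, and put $v=u-u'$. Since $2\Pi_-=1-\Pi_0-iH$, we have $2v=iPw-\Pi_0w+(\Pi_0w)'$. Thus $\cQ(Pw)=4\cQ(v)$.

Write $\approx$ for equality up to a fixed smoothing operator applied to $u$. From $B_0u=0$ we get
\[
0\approx Bu=u-\tfrac12\Pi_-'u+u'-\tfrac12\Pi_-u' .
\]
Apply $\Pi'$ and use \eqref{eq:commute} together with $u'=\Pi_-'u'$. This gives $\Pi'u\approx0$, and hence $\Pi u'\approx0$. The displayed relation then becomes $u+u'\approx0$. So
\begin{equation}\label{eq:v}
v\approx2u,\qquad \Pi v\approx0,\qquad \Pi'v\approx0 .
\end{equation}

It remains to see that $\cQ$ is coercive on such $v$, modulo a compact form. With $D=-i\p$, let $A=\theta_t(|D_\theta|+\Pi_0)$. On each fiber, $A$ is self-adjoint and strictly positive in $L^2(dt)$. It differs from $|D_t|$ by an operator satisfying \eqref{eq:K}, and $A\Pi_-=-D_t\Pi_-$. By \eqref{eq:v},
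\[
Av\approx-D_tv,\qquad A'v\approx-D_sv .
\]

Let $\Lambda=(1+|D_t|)^{1/2}$ and $A_1=\Lambda^{-1}A\Lambda^{-1}$. On each fiber, $A_1$ is positive, injective, and the identity plus a compact operator. It depends continuously on $s$, so $A_1\ge c>0$ on $L^2(Y)$. By \eqref{eq:K}, the operators $\Lambda'A_1\Lambda'^{-1}-A_1$ and $(A_1-1)(A_1'-1)$ are compact. So $A_1$ commutes with $A_1'$ modulo compact operators, and then so does $A_1^{1/2}$. With $f=\Lambda\Lambda'v$, we obtain
\begin{align*}
(A'v,Av)&=(\Lambda A_1'\Lambda^{-1}f,\Lambda'A_1\Lambda'^{-1}f)\\
&=(A_1'A_1^{1/2}f,A_1^{1/2}f)+(\text{a compact form in }f).
\end{align*}
The first term is at least $c^2\|f\|^2$. Thus $\cQ(v)$, as a form in $u$, is coercive for the norm $\|\Lambda\Lambda'u\|$ modulo a compact form. It is therefore positive definite on a subspace of finite codimension in $TS_0(C^\infty)$. This proves the second assertion.
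\end{proof}

\subsection{Consequences of closed range}

From here until the end of Section \ref{sec:metric}, {\em we assume $(iii)$}.

Choose a smoothing operator $B_1$ of finite rank, with invariant values, such that $TB_1=1$ on $\Ran TS_0$. Put $\cR=B_0+B_1(1-TB_0)$. Then $\cR$ is bounded on every $H^r(Y)$, and $T\cR T=T$. Averaging over the antipodal map, we arrange that $\cR$ preserves parity. The operator
\[
S=1-\cR T
\]
is a continuous projection of $C^\infty(\cG)$ onto $\cA$.

\begin{Lemma}\label{lem:linear}
\begin{enumerate}
\item For $a\in C^\infty(\cG)$, we have $S(ae^{il\varphi})=ae^{il\varphi}+O(l^{-\infty})$ in $C^\infty(\cG)$ as $l\to+\infty$. There are also elements of $\cA_2$ with this asymptotic behavior.
\item For $b\in C^\infty(Y)$, there is a smooth invariant $a$ with $b-a$ holomorphic if and only if $\int_Ybk\,\omega=0$ for all $k\in\cA_2$. One may then take $a=\cR\Pi_-b$.
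\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The first statement follows from \eqref{eq:osc}. For a large odd $l_0$, the element $\lambda=Se^{il_0\varphi}$ is odd and nowhere zero on $\cG$. Then $\lambda^2S(\lambda^{-2}ae^{il\varphi})\in\cA_2$ proves the second.

(2) A smooth density on $Y$ annihilates the invariant functions exactly when it changes sign under $\alpha$. Dividing by $\sin\psi$, we see that it then has the form $k\omega$ with $k$ smooth and invariant. It also annihilates the holomorphic functions exactly when $k\sin\theta$ has only positive modes. For the modes of $k$, this means $k_{m-1}=k_{m+1}$ for $m\le0$. As these tend to zero, it is equivalent to $k\in\cA_2$. This proves necessity.

For sufficiency, pair $(1-T\cR)\Pi_-b$ with a smooth test function. As a functional of $b$, this is continuous on every $H^r$, so it is given by a smooth density. It vanishes on invariant and on holomorphic functions, so the density is $k\omega$ with $k\in\cA_2$. Under the hypothesis on $b$ we conclude that $\Pi_-b=T\cR\Pi_-b$.
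\end{proof}

\section{Loops and their trace algebras}\label{sec:loops}

\subsection{Principal loops}

Call a loop $q$ {\em principal} if there is an even $a\in C^\infty(\cG)$ such that
\begin{equation}\label{eq:F}
F=(p-q(\varphi))\,e^{i\varphi+a}\in\cA .
\end{equation}

\begin{Lemma}\label{lem:principal}
The principal loops are the boundary loops and the transversal loops satisfying \eqref{eq:moment}. Boundary loops also satisfy \eqref{eq:moment}. On the set of transversal principal loops, $a$ can be chosen to depend continuously on $q$ in $C^\infty$.
\end{Lemma}

\begin{proof}
Let $q$ be principal, and apply Lemma \ref{lem:RH} to $F$ on the fiber over $s$. It shows that $q_s-q$ vanishes identically or has only simple zeros. Hence $q$ is a boundary loop or is transversal.

Now let $q$ be any loop of one of these two kinds. On $Y$ we can write
\[
p-q=e^b\ell,\qquad \ell=c_1(s)\cos\theta+c_2(s)\sin\theta,
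\]
with $b,c_1,c_2$ smooth and real, and $b$ even. For transversal $q$, take $\ell=\sin(\theta_0(s)-\theta)$, where $\theta_0(s)\in(0,\pi)$ is the zero of $p-q$. Then $b$ depends continuously on $q$. For $q=q_{s_0}$, use
\begin{equation}\label{eq:product}
p-q_{s_0}=2\sin\frac{s-s_0}2\,\sin\frac{t-s_0}2
\end{equation}
and take $\ell=\sin\frac{s-s_0}2\,\sin(\theta-\theta(s,s_0))$. In this case too we denote by $\theta_0(s)\in(0,\pi)$ the zero of $\ell$, for $s\ne s_0$.

Put $b_1=b+i(\psi-\theta)$, so that $F=e^{is}\mu\ell\,e^{a+b_1}$. The factor $\mu\ell$ is a quadratic polynomial in $\mu$ with both roots on the unit circle. By the division property, $F$ is holomorphic if and only if $e^{a+b_1}$ is. By the argument principle, this holds if and only if $a+b_1$ is holomorphic. Lemma \ref{lem:linear} now shows that $q$ is principal exactly when
\begin{equation}\label{eq:obstruction}
\int_Yb_1k\,\omega=0\qquad\text{for all }k\in\cA_2,
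\end{equation}
and that one can take $a=-\cR\Pi_-b_1$. This gives the continuity statement.

For even $k$, both \eqref{eq:obstruction} and \eqref{eq:moment} hold by parity. So let $k$ be odd. In $b=\log|p-q|-\log|\ell|$, the first term is invariant and contributes nothing. For the second term we use that, when $0<\theta<\pi$,
\[
\log\big(1-e^{2i(\theta-\theta_0)}\big)=\log|2\sin(\theta-\theta_0)|+i\Big(\theta-\theta_0-\frac\pi2\Big)+i\pi1_{\theta<\theta_0}.
\]
The left side is even and holomorphic, as is any function of $s$ alone. Such functions integrate to zero against $k\omega$ on $Y$, and by parity also on $Y_+$. On $Y_+$, the condition $\theta<\theta_0$ means $p>q$. Therefore
\[
\int_Yb_1k\,\omega=2i\int_{Y_+}\big(\psi+\pi1_{p>q}\big)k\,\omega .
\]

Let $m(q)=\int_{\{p>q\}}k\varrho\,d\varphi\,dp$. By \eqref{eq:fiber},
\[
\frac d{ds}m(q_s)=-\int k\sin\theta\,d\theta=0 .
\]
The average of $1_{p>q_s}$ over $s$ is $1-\psi/\pi$, and $\int_{Y_+}k\,\omega=0$. Hence $\int_Yb_1k\,\omega=2\pi i\,(m(q)-m(q_0))$. So \eqref{eq:obstruction} is equivalent to \eqref{eq:moment}, and it holds for boundary loops.
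\end{proof}

The moment conditions give all the a priori bounds on loops that we need.

\begin{Lemma}\label{lem:bounded}
The principal loops form a bounded subset of $C^\infty(\T)$.
\end{Lemma}

\begin{proof}
Insert $k=\varrho^{-1}e^{il\varphi}+O(l^{-\infty})$ from Lemma \ref{lem:linear} into \eqref{eq:moment}. Since $|q|\le1$, we get $\int qe^{il\varphi}d\varphi=O(l^{-\infty})$ as $l\to+\infty$, uniformly in $q$. As $q$ is real, this bounds all its Fourier coefficients.
\end{proof}

\subsection{Traces}

For a principal loop $q$, let $R_q=\{w|_q:w\in\cA\}$. Let $\pi_j$ be the projection of $C^\infty(\T)$ onto the space $V_j$ of functions with frequencies $\ge j$ in $\varphi$. By Lemma \ref{lem:linear}, the operator $S-1:V_0\to C^\infty(\cG)$ is smoothing. Put $E_qh=(Sh)|_q$.

Fix $j\ge2$ so large that $\|E_qh-h\|_{L^2}\le\frac12\|h\|_{L^2}$ for all $h\in V_j$ and all loops $q$. Then $\pi_jE_q$ is invertible on $V_j$, and its inverse is the identity plus a smoothing operator. Consequently $E_qV_j$ is closed in $C^\infty(\T)$, and
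\begin{equation}\label{eq:decomp}
R_q=E_qV_j\oplus N_q,\qquad N_q:=R_q\cap\ker\pi_j .
\end{equation}

\begin{Lemma}\label{lem:trace}
\begin{enumerate}
\item Let $q$ be transversal and principal, and let $\eta=(\varrho/\p_pF)|_q\,d\varphi$. Then
\[
R_q=\Big\{f\in C^\infty(\T):\ \int_\T f\,k|_q\,\eta=0\ \text{ for all }k\in\cA_2\Big\},
\]
and $N_q$ is finite-dimensional.
\item If $q=q_{s_0}$, then $R_q=\cH_\theta$, with $\theta$ the angle on the fiber over $s_0$, and $\dim N_q=j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Regard $f\in C^\infty(\T)$ as an invariant function on $Y$. Choose $f_1=c_0(s)+c_1(s)\mu$ equal to $f$ at the two zeros of $F$ on each fiber. Then $b=(f-f_1)/F$ is smooth. The invariant functions with trace $f$ on $q$ are
\[
f-Fc=f_1+F(b-c),\qquad c\in C^\infty(\cG).
\]
We saw that $F$ is $\mu\ell$ times an invertible holomorphic function. So $f-Fc$ is holomorphic exactly when $b-c$ is. By Lemma \ref{lem:linear}, $f\in R_q$ if and only if $\int_Ybk\,\omega=0$ for all $k\in\cA_2$.

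Split this integral into two principal values by removing $\{|p-q|<\epsilon\}$. The term containing $f/F$ vanishes by invariance. On each fiber, $f_1k\sin\theta/F$ extends holomorphically to $|\mu|<1$, vanishes at $\mu=0$, and has at most simple poles at the two zeros of $F$. Its principal value integral in $\theta$ is therefore $\pi i$ times the sum of the values of $fk\sin\theta/\p_\theta F$ at these zeros. By \eqref{eq:fiber} and \eqref{eq:zeros}, along each of the two curves of zeros,
\[
\frac{fk\sin\theta}{\p_\theta F}\,ds=\frac{fk\varrho\sin\psi}{\p_pF\,(q_s-q)'}\,ds=-fk\,\eta .
\]
On each curve $\varphi$ makes one positive turn as $s$ does. Hence $\int_Ybk\,\omega=2\pi i\int_\T f\,k|_q\,\eta$, which proves the formula for $R_q$.

Taking $k=\varrho^{-1}(\p_pF)e^{il\varphi}+O(l^{-\infty})$, we find
\begin{equation}\label{eq:negative}
|\hat f(-l)|\le C_Nl^{-N}\|f\|_{L^1},\qquad f\in R_q,\ l\ge1 .
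\end{equation}
So the $L^2$ unit ball of $N_q$ is precompact, and $\dim N_q<\infty$.

(2) Clearly $E_qV_j\subset R_q\subset\cH_\theta$. The map $\pi_j:\cH_\theta\to V_j$ is Fredholm, and its index is $j$, as one sees by deforming $\theta$ linearly to $\varphi$. It is onto, so its kernel has dimension $j$. Thus $E_qV_j$ has finite codimension in $\cH_\theta$, and $R_q$ is closed. It remains to approximate $\mu^n$, $n\ge0$, by elements of $R_q$.

Let $c(\varphi)$ be the restriction of $(\mu^n)'$ to the fiber over $s_0$, and put
\[
w_l=e^{il(s-s_0)}\mu^n+e^{il(t-s_0)}(\mu^n)'-e^{2il(\varphi-s_0)}c(\varphi).
\]
This function is invariant and equals $\mu^n$ on that fiber. By \eqref{eq:osc}, $\Pi_-w_l=O(l^{-\infty})$. Hence $(Sw_l)|_q\to\mu^n$ in $C^\infty$.
\end{proof}

\subsection{Disc algebras}

If a nonzero function on $\T$ has a highest frequency in $\varphi$, we call that frequency its {\em degree}. Degrees add under multiplication. For $l\ge j$, the element
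\[
e_l(q)=E_q(\pi_jE_q)^{-1}e^{il\varphi}\in R_q
\]
has degree $l$ and depends continuously on $q$. It equals $e^{il\varphi}+O(l^{-\infty})$ in $C^\infty$, uniformly over principal loops. We fix $l$ so large that $e_l(q)$ has winding number $l$ and $e_{l+1}(q)/e_l(q)$ is uniformly $C^1$-close to $e^{i\varphi}$. Then $(e_l(q),e_{l+1}(q))$ embeds $\T$ in $\C^2$, for all principal loops and their limits.

\begin{Lemma}\label{lem:disc}
For a principal loop, $\dim N_q\le j$. Equality holds if and only if $R_q$ contains an element of degree one. In that case $R_q=\cH_\vartheta$ for an angle $\vartheta$.
\end{Lemma}

\begin{proof}
An element of $R_q$ of degree $\le0$ is constant, since otherwise its powers would span an infinite-dimensional subspace of $N_q$. So $N_q$ has a basis with distinct degrees in $\{0,\dots,j-1\}$. All these degrees occur exactly when the degree one occurs.

Suppose $G\in R_q$ has degree one. Replacing $G$ by its odd part, we may assume it is odd. Subtracting multiples of its powers, we see that every element of $R_q$ of finite degree is a polynomial in $G$. This applies to $e_l(q)$ and $e_{l+1}(q)$. Hence $G$ embeds $\T$ as a smooth Jordan curve. The curve is positively oriented, because $e_l(q)$ has positive winding number.

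By \eqref{eq:decomp}, $R_q$ is closed and its elements of finite degree are dense. So $R_q$ is the closure of $\C[G]$ in $C^\infty(\T)$. This closure consists of the boundary values of functions holomorphic inside the curve and smooth up to it. Let $\zeta$ be a Riemann map from the inside of the curve to the unit disc, with $\zeta(0)=0$. It is odd and extends to a diffeomorphism of the closures. Define $\vartheta$ by $e^{i\vartheta}=\zeta\circ G$.
\end{proof}

We define
\[
\cM=\{q:\ q\text{ is principal and }\dim N_q=j\}\subset C^\infty(\T).
\]
It contains the boundary loops. It is also open in the set of principal loops. Indeed, suppose the traces of $w_1,\dots,w_j\in\cA$ on $q$ are independent modulo $E_qV_j$. The projection $1-E_q(\pi_jE_q)^{-1}\pi_j$ depends continuously on $q$, so the same is true for nearby loops.

\section{The surface of loops}\label{sec:surface}

\subsection{Compactness}

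\begin{Proposition}\label{prop:compact}
$\cM$ is compact in $C^\infty(\T)$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:bounded}, it suffices to consider $q^i\in\cM$ converging to a loop $q$, and to prove $q\in\cM$. The limit satisfies \eqref{eq:moment}. We may assume that it is not a boundary loop, and hence that all $q^i$ are transversal.

\smallskip\noindent{\bf Step 1: bounds on the angles.}
For $f\in R_{q^i}$, Cauchy's theorem gives $\int f\,d(E_{q^i}e^{im\varphi})=0$ for $m\ge1$. So \eqref{eq:negative} holds with constants independent of $i$. Choose odd $G_i\in R_{q^i}$ of degree one, with $\|G_i\|_{L^2}=1$. A subsequence converges in $C^\infty$ to an odd, and therefore nonconstant, function $G$ of degree $\le1$.

The functions $e_l(q^i)$ and $e_{l+1}(q^i)$ are polynomials of degree at most $l+1$ in $G_i$. The powers of $G$ are linearly independent, so the coefficients of these polynomials converge. Thus $e_l(q)$ and $e_{l+1}(q)$ are polynomials in $G$, and $G$ is an embedding. The Jordan curves $G_i(\T)$ therefore converge smoothly to a smooth Jordan curve about $0$. Schauder estimates and the Hopf lemma for their Green functions give
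\begin{equation}\label{eq:angles}
C^{-1}\le d\vartheta_i/d\varphi\le C,
\end{equation}
where $R_{q^i}=\cH_{\vartheta_i}$.

\smallskip\noindent{\bf Step 2: the limit is transversal.}
For $s_0\in\T$ and $0<r<1$, consider the invariant function
\[
m=\frac{1+re^{i(s-s_0)}}{1-re^{i(s-s_0)}}+\frac{1+re^{i(t-s_0)}}{1-re^{i(t-s_0)}} .
\]
By \eqref{eq:osc}, $\Pi_-m$ is bounded in $C^\infty(Y)$ uniformly in $r$ and $s_0$. Hence so is $Sm-m$. For a fixed large $C_0$, the function $w=Sm+C_0\in\cA$ satisfies
\[
\Re w\ge\Re m>0,\qquad |w|\le|m|+2C_0 .
\]
Let $f_i$ be the holomorphic function on the unit disc with boundary values $w|_{q^i}$ in the variable $e^{i\vartheta_i}$. It has positive real part, so $|f_i|^{-1/2}\le\sqrt2\,\Re f_i^{-1/2}$. The mean value property gives
\begin{equation}\label{eq:kolm}
\frac1{2\pi}\int|f_i|^{-1/2}d\vartheta_i\le\sqrt2\,|f_i(0)|^{-1/2}.
\end{equation}

Since $q$ is not a boundary loop, there is $c>0$ such that, for all $s_0$ and all large $i$, we have $|q^i-q_{s_0}|\ge c$ on a set of measure at least $c$. On this set $m|_{q^i}$ is uniformly bounded, by \eqref{eq:product}. So \eqref{eq:angles} and \eqref{eq:kolm} give $|f_i(0)|\le C$, uniformly in $i$, $r$ and $s_0$. Therefore
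\[
\frac1{2\pi}\int\frac{1-r^2}{|1-re^{i(s-s_0)}|^2}\,d\vartheta_i\le\Re f_i(0)\le C,\qquad s=s_{q^i}(\varphi).
\]
Letting $r\to1$ gives $d\vartheta_i/ds\le C$ at $s_0$. By \eqref{eq:angles}, $s_{q^i}'\ge c_1>0$ everywhere. Moreover
\[
2\arccos q^i(\varphi)=s_{q^i}(\varphi+\pi)-s_{q^i}(\varphi)\ge\pi c_1 .
\]
As loops are odd, this keeps $|q^i|$ away from $1$. Hence $|q|<1$ and $s_q'\ge c_1$.

\smallskip\noindent{\bf Step 3: conclusion.}
By Lemma \ref{lem:principal}, $q$ is principal, and the forms $\eta_i$ of Lemma \ref{lem:trace} can be chosen to converge to $\eta$. Passing to the limit in Lemma \ref{lem:trace}(1) gives $G\in R_q$. Since $G$ is nonconstant, it has degree one. So $q\in\cM$.
\end{proof}

\subsection{Smooth structure}

The system \eqref{eq:moment} is overdetermined. We therefore perturb the function $F$ in \eqref{eq:F} within $\cA$, which leads to a Fredholm problem.

\begin{Proposition}\label{prop:smooth}
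$\cM$ is a smooth surface with boundary, smoothly embedded in $C^\infty(\T)$, and $\p\cM=\{q_s:s\in\T\}$. For each $\varphi$, the function $q\mapsto q(\varphi)$ has no critical point on $\cM$.
\end{Proposition}

\begin{proof}
Fix $q^0\in\cM$, with $F^0$ as in \eqref{eq:F} and $R_{q^0}=\cH_\vartheta$. Using \eqref{eq:decomp}, define a linear map $L:R_{q^0}\to\cA$ by $L(E_{q^0}h)=Sh$ for $h\in V_j$, and by a parity-preserving choice of extensions on $N_{q^0}$. Then
\[
Lf=f(\varphi)+K_1f,\qquad (K_1f)|_{q^0}=0,
\]
where $K_1$ is smoothing with values in $C^\infty(\cG)$. Extend $F^0$ and the functions $K_1f$ from $\cG$ to $\T\times\R$ by a continuous linear operator which preserves parity. Consider the equation
\begin{equation}\label{eq:nonlinear}
(F^0+K_1f)|_q+f=0 .
\end{equation}
Here $q\in H^1(\T)$ is real and odd, and $f$ is an even element of the $H^1$ closure of $\cH_\vartheta$. The left side is a smooth map into the even functions in $H^1(\T)$. Its derivative at $(q^0,0)$ is
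\[
(\dot q,\dot f)\longmapsto(\p_pF^0)|_{q^0}\,\dot q+\dot f .
\]
By Lemma \ref{lem:RH}, this is onto and has a two-dimensional kernel. So the solutions near $(q^0,0)$ form a smooth surface $\mathcal U$. After shrinking it, the projection $(q,f)\mapsto q$ is an embedding. The description of the kernel also shows that $q\mapsto q(\varphi)$ has nonzero differential at $q^0$, for each $\varphi$.

\smallskip\noindent{\bf The solutions are smooth.}
For a solution, $\Phi=F^0+K_1f$ is smooth, and so is $(1-\pi_0)f$. Suppose $q\in H^m$, $m\ge1$, and put $n=(\p_p\Phi)|_q\in H^m$. Differentiating \eqref{eq:nonlinear} gives $(1-\pi_0)(nq')\in H^m$. Factor $n=\rho e^{i\varphi}e^h$ as in Lemma \ref{lem:RH}, now with $\rho,h\in H^m$ and with the angle $\varphi$. It follows that $(1-\pi_0)(e^{i\varphi}\rho q')\in H^m$. Since $\rho q'$ is real, $q\in H^{m+1}$. Thus $q$ and $f$ are smooth.

The same regularity argument applies to the linearized equation at any solution. So the linearization is onto in each $H^m$, with the same kernel. Hence $\mathcal U$ is a smooth surface in each $H^m$.

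\smallskip\noindent{\bf Near $q^0$, $\cM$ is the part of $\mathcal U$ where $|q|\le1$.}
Let $(q,f)\in\mathcal U$ with $|q|\le1$. Then $F=F^0+Lf\in\cA$ vanishes on the graph of $q$, and
\[
\frac{F}{p-q}=\frac{\Phi(\varphi,p)-\Phi(\varphi,q(\varphi))}{p-q(\varphi)}
\]
is smooth, odd and uniformly close to $F^0/(p-q^0)$. So $q$ is principal. It lies in $\cM$, because $\cM$ is open among principal loops.

Conversely, let $q\in\cM$ be near $q^0$. The map $f\mapsto(Lf)|_q$ sends $R_{q^0}$ into $R_q$. Its image contains $E_qV_j$ and $j$ elements independent modulo that space. So it is onto. It preserves parity and is close to the identity in $H^1$. Hence $-F^0|_q=(Lf)|_q$ for a small even $f$, which is \eqref{eq:nonlinear}.

\smallskip
If $q^0$ is transversal, the constraint $|q|\le1$ holds on a whole neighborhood of $q^0$. If $q^0$ is a boundary loop, it has a unique maximum, which is nondegenerate. Then $\max q$ is a smooth function on $\mathcal U$ with nonzero differential, and $\{\max q\le1\}$ is a half-neighborhood. A principal loop with maximum $1$ is a boundary loop, by Lemma \ref{lem:principal}. This identifies $\p\cM$.
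\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Construction of the metric}\label{sec:metric}

\begin{proof}[Proof of Theorem \ref{thm:range}]
Only $(iii)\Rightarrow(i)$ remains. We write $x$ for a point of the compact surface $\cM$ and $q_x$ for the corresponding loop.

\smallskip\noindent{\bf Step 1: the unit circles are ellipses.}
Let $\dot q\in T_x\cM$. Differentiating \eqref{eq:moment} gives
\begin{equation}\label{eq:linmoment}
\int_\T(k\varrho)|_{q_x}\,\dot q\,d\varphi=0,\qquad k\in\cA_2 .
\end{equation}
We have $R_{q_x}=\cH_\vartheta$, so $e^{i\vartheta}$ is the trace of an odd element $\lambda\in\cA$. For $m\ge2$ we have $\lambda^m\in\cA_2$. By \eqref{eq:linmoment}, the real odd density $\varrho\,\dot q\,d\varphi$ annihilates $e^{im\vartheta}$ for all $m\ge2$. Therefore
\begin{equation}\label{eq:ellipse}
\varrho|_{q_x}\,\dot q\,d\varphi=\big(e^1(\dot q)\cos\vartheta+e^2(\dot q)\sin\vartheta\big)\,d\vartheta
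\end{equation}
for two linear forms $e^1,e^2$ on $T_x\cM$. They are independent, since together they determine $\dot q$. Define
\[
g_x=(e^1)^2+(e^2)^2 .
\]

Let $\Theta(x,\varphi)\in T_x^*\cM$ be the unique solution of $\p_\varphi\Theta=\varrho|_{q_x}\,d_xq_x$ which is odd in $\varphi$. Explicitly,
\[
\Theta=d_xU,\qquad U(x,\varphi)=-\frac12\int_\varphi^{\varphi+\pi}\int_0^{q_x(\varphi_1)}\varrho(\varphi_1,p)\,dp\,d\varphi_1 .
\]
By \eqref{eq:ellipse}, $\Theta=e^1\sin\vartheta-e^2\cos\vartheta$. So $\varphi\mapsto\Theta(x,\varphi)$ parametrizes the unit circle of $g_x$ in $T_x^*\cM$. A quadratic form on a plane is determined by its values at three pairwise independent vectors, and $\Theta$ is smooth. Hence $g$ is smooth up to the boundary. The map $\Theta$ identifies $\cM\times\T$ with the unit cotangent bundle, and under this identification $\Theta$ is the canonical one-form.

\smallskip\noindent{\bf Step 2: the geodesics.}
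The map $\gamma:\cM\times\T\to\cG$, $\gamma(x,\varphi)=(\varphi,q_x(\varphi))$, has surjective differential by Proposition \ref{prop:smooth}. Moreover
\begin{equation}\label{eq:symplectic}
d\Theta=d\varphi\wedge\p_\varphi\Theta=\gamma^*(\varrho\,d\varphi\wedge dp).
\end{equation}
The kernel of $d\Theta$ is spanned by the geodesic vector field. So the geodesics of $g$ are exactly the level curves of the functions $f_\varphi(x)=q_x(\varphi)$.

The function $f_\varphi$ has no critical point and restricts to $\cos(\varphi-s)$ on the boundary. It takes each of the values $\pm1$ at a single point, which lies on the boundary. Its level sets near these two points are single arcs. Over $(-1,1)$, both $f_\varphi$ and its restriction to $\p\cM$ are proper submersions. So every level set $\{f_\varphi=p\}$, $|p|<1$, is a single arc with endpoints $\varphi\mp\arccos p$. Thus $\cM$ is a disc and $g$ is non-trapping.

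\smallskip\noindent{\bf Step 3: simplicity.}
The level curves of $f_\varphi$ form a foliation by geodesics. Along each of them, $|df_\varphi|^{-1}$ is therefore a nowhere vanishing solution of the Jacobi equation. By Sturm's theorem there are no conjugate points.

The Hessian of $f_\varphi$ vanishes on $\ker df_\varphi$. At the boundary point $s=\varphi$, this kernel is tangent to $\p\cM$, and the second derivative of $f_\varphi$ along the boundary is $-1$. So $df_\varphi(\nabla_{\p_s}\p_s)=-1$. Since $f_\varphi$ decreases inward, the curvature vector of the boundary points strictly inward. Hence $(\cM,g)$ is simple.

\smallskip\noindent{\bf Step 4: the boundary distance.}
Parametrize the oriented geodesics by their endpoints $(s,t)$. The measure $|d\Theta|$ on them is $\p_s\p_td_g\,ds\,dt$. By \eqref{eq:symplectic} and Step 2, it is also $\varrho\,d\varphi\,dp=\p_s\p_td\,ds\,dt$. So $d_g$ and $d$ have the same mixed derivative off the diagonal. Both are symmetric and vanish on the diagonal, so both satisfy
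\[
2d(s,t)=\int_s^t\int_t^{s+2\pi}\p_{s_1}\p_{t_1}d(s_1,t_1)\,dt_1\,ds_1,\qquad s<t<s+2\pi .
\]
Hence $d_g=d$.
\end{proof}

\subsection{Reconstruction}

\begin{proof}[Proof of Theorem \ref{thm:inversion}]
By Theorem \ref{thm:range}, condition $(iii)$ holds, and the surface $\cM$ constructed above has boundary distance function $d$. Two simple surfaces with the same boundary distance function are isometric by a map fixing the boundary \cite{PU1}. So we may take $M=\cM$. By Step 2, the geodesics through $x$ form the loop $q_x$.

It remains to show that every transversal loop $q$ satisfying \eqref{eq:moment} belongs to $\cM$. Such a loop is principal; let $F$ be as in \eqref{eq:F}. Take $0<\varphi_2-\varphi_1<\pi$. Since $s_q$ is increasing, the chords $(\varphi_1,q(\varphi_1))$ and $(\varphi_2,q(\varphi_2))$ have interlaced endpoints. The corresponding geodesics meet at a point $x$. The odd function $q_x-q$ then has at least four zeros, and
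\[
(q_x-q)\,e^{i\varphi+a|_{q_x}}=F|_{q_x}\in\cH_\vartheta .
\]
Lemma \ref{lem:RH} forces $q=q_x$.

Finally, the integral in \eqref{eq:crofton} is the Liouville measure of the oriented geodesics which separate $x$ from $y$. These are the geodesics which cross the segment from $x$ to $y$, and each does so once. By Crofton's formula, their measure is four times the length of the segment.
\end{proof}

\subsection{Limits and non-Riemannian data}

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), the angles $\theta$ converge in $C^\infty$. Hence so does $Pw$ for each fixed $w$, and \eqref{eq:main} passes to the limit. Assertion (2) follows from Theorem \ref{thm:range} and Proposition \ref{prop:rank}, since a real quadratic form and its Hermitian extension have the same positive index.

For (3), we have $\tilde d=2\sin\psi+\epsilon u$ with $u=\sin^3\psi\cos4\varphi$. This is admissible for small $\epsilon$. By \eqref{eq:theta}, $\theta=\psi+\epsilon\beta+O(\epsilon^2)$ with $\beta=\p_su/\sin\psi$. Take the odd invariant function
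\[
w=e^{i\varphi}=e^{is}\mu-i\epsilon\beta e^{i\varphi}+O(\epsilon^2).
\]
On odd functions $H=-i+2i\Pi_-$. So $Pw=2\epsilon v+O(\epsilon^2)$ in $C^\infty$, where
\[
v=1_{\sigma<0}(\beta'e^{i\varphi})-1_{\tau<0}(\beta e^{i\varphi}).
\]
Let $v_-$ be the part of $v$ with $\sigma,\tau<0$. We have
\[
\beta'-\beta=\frac{\p_tu-\p_su}{\sin\psi}=\frac32\sin2\psi\cos4\varphi .
\]
Hence $v_-=\frac34e^{-3i\varphi}\sin2\psi$, and $\cQ(v_-)>0$.

The remainder $v-v_-$ is a trigonometric polynomial with $\sigma\tau<0$, and it changes sign under $\alpha$. At $\epsilon=0$, the operator $P$ is the multiplier $-i(\sgn\sigma-\sgn\tau)$. So there is an invariant trigonometric polynomial $w_1$ which it sends to $-2(v-v_-)$. Then
\[
\cQ\big(P(w+\epsilon w_1)\big)=4\epsilon^2\cQ(v_-)+O(\epsilon^3)>0
\]
for small $\epsilon\ne0$, and \eqref{eq:main} fails.
\end{proof}

\end{document}
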